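\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bl}{{\boldsymbol{\lambda}}}
\newcommand{\Fus}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
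\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Universality of Fusion Products]{Universality of Fusion Products of\\ Evaluation Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fusion products are the local representations of current algebras and automorphic Lie algebras that arise when the evaluation points of an irreducible representation collide. We determine what their graded characters can record about these points. A function of $k$ of the points is an integer combination of the graded multiplicities of some fusion product of simple modules if and only if it is affine invariant and constructible over $\Q$. Thus every algebraic relation over $\Q$ between the affine ratios of the points makes some graded character jump, whereas Feigin and Loktev expected that none does. We also construct fusion products that determine any prescribed number of their points up to an affine map, and we give an explicit jump of the graded character for every simple Lie algebra of rank at least three.
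\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a complex simple Lie algebra and $\g[t]$ its current algebra. A finite-dimensional irreducible representation of $\g[t]$ is a tensor product of simple $\g$-modules evaluated at distinct points $z_1,\ldots,z_r$. When the points move to the origin along the rays $\varepsilon z_i$, the representation degenerates to a graded representation of $\g\otimes\C[t]/(t^r)$, the \emph{fusion product} of Feigin and Loktev \cite{FL}. Duffield, Knibbeler and Lombardo \cite{DKL} identified these truncated current algebras with the local quotients of an automorphic Lie algebra at a point with trivial stabiliser. They proved that automorphic Lie algebras are wild, and proposed the bricks as a class of representations that might still be understood. Fusion products are bricks, and they link the local representation theory to the irreducible representations classified in \cite{NSS}.

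The basic question is how a fusion product depends on the points. Feigin and Loktev observed that its graded character is constant on a Zariski open set of configurations. They expected this set to contain every configuration, and conjectured that even the isomorphism class is constant \cite[Sections 1.2 and 1.3]{FL}. They proved this for simple $\fsl_2$-modules. Independence is also known for Kirillov--Reshetikhin modules \cite{AK,DFK,Na} and for many families of Weyl and Demazure modules \cite{CL,FoL,CV,KL,Du}. The general question is listed as open in \cite{Du} and, more recently, in \cite{KM}.

This paper determines exactly which kinds of dependence occur. There are two evident restrictions: the graded character is unchanged by affine maps of the line, and it is computed by ranks of matrices over $\Q[z_1,\ldots,z_r]$. Our main result, Theorem~\ref{thm:main}, says that there are no others. Given any polynomial equations over $\Q$ in the ratios
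\[
\xi_j=\frac{z_j-z_1}{z_2-z_1},\qquad 3\le j\le k,
\]
we find simple $\fsl_N$-modules $V(\lambda_1),\ldots,V(\lambda_r)$ and a fixed integer combination of the graded weight multiplicities of their fusion product which equals $1$ when the equations hold and $0$ when they do not, wherever $z_{k+1},\ldots,z_r$ are placed. In particular the conjecture fails, and it cannot be repaired by excluding a fixed proper closed set of configurations: only configurations with algebraically independent ratios are generic for all weights. This is a universality theorem in the spirit of Mn\"ev \cite{Mn} and Vakil \cite{Va}. The numbers $N$ and $r$ depend on the equations.

The proof uses two known constructions. One is the weighted PBW degeneration of a simple module, with its essential monomials \cite{FFL,FFL2,FFR,FFFM}. The other is the degree filtration on the functions on a finite set of points \cite{GP}, which was related to fusion products in \cite{Ke}. Our starting observation is that additional tensor factors with large highest weights force a weighted PBW degeneration upon the other factors.

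In Section~\ref{sec:points}, we use this observation to find the Hilbert functions of certain finite point sets inside graded characters of fusion products. In Section~\ref{sec:graphs}, we show that in type $A$ these point sets encode a covering problem for graphs. In Section~\ref{sec:main}, we encode matrices of linear forms by such covering problems, and deduce the main theorem together with a reconstruction theorem for the points. Section~\ref{sec:rank} gives an explicit jump of the graded character for every $\g$ of rank at least three, and Section~\ref{sec:further} lists what remains open.

\section*{Notation}
We write $I$ for the set of nodes of the Dynkin diagram of $\g$, and $\alpha_i$, $h_i$, $\omega_i$ for the simple roots, simple coroots and fundamental weights. For a positive root $\alpha\in\Phi^+$, we let $f_\alpha$ be a Chevalley root vector of weight $-\alpha$. These span a subalgebra $\n$. The simple module of highest weight $\lambda$ is $V(\lambda)$, with highest weight vector $v_\lambda$. In a module of highest weight $\lambda$, a vector of weight $\lambda-\beta$ has \emph{depth} $\beta$, and a subscript $\beta$ denotes the subspace of this depth. We write $\gamma\le\beta$ if $\beta-\gamma$ is a nonnegative integer combination of simple roots.

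The set of $r$-tuples of distinct complex numbers is $\Conf_r$, and the indicator function of a set $Y$ is $\one_Y$. For a finite subset $X$ of an affine space, $\C[X]_{\le s}$ is the space of functions on $X$ given by polynomials of degree at most $s$.

\section{Preliminaries}

\subsection{Fusion Products}
Let $\bl=(\lambda_1,\ldots,\lambda_r)$ be dominant weights and $z\in\Conf_r$. On $V=\bigotimes_iV(\lambda_i)$, let $x\otimes t^s$ act as $\sum_iz_i^sx^{(i)}$, where $x^{(i)}$ acts on the $i$-th factor. The vector $v=\bigotimes_iv_{\lambda_i}$ is cyclic. The grading by degree in $t$ gives a filtration
\[
F_dV=U(\g[t])_{\le d}\,v=U(\n[t])_{\le d}\,v,
\]
where the second equality follows from the PBW theorem.

\begin{defn}[\cite{FL}]
The \emph{fusion product} is the graded $\g[t]$-module $\Fus(\bl,z)=\bigoplus_dF_dV/F_{d-1}V$. Its \emph{graded character} is the collection of numbers
\[
m_{\beta,d}(\bl,z)=\dim\,(F_dV/F_{d-1}V)_\beta .
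\]
\end{defn}

The fusion product is generated by its one-dimensional subspace of depth zero. It is therefore a brick, and the annihilator of its generator depends only on its isomorphism class as a $\g[t]$-module. Since $\g\otimes\prod_i(t-z_i)\C[t]$ kills $V$, the ideal $\g\otimes t^r\C[t]$ kills $\Fus(\bl,z)$.

\begin{rem}\label{rem:alia}
Let $\mathfrak A$ be an automorphic Lie algebra with base Lie algebra $\g$, and let $t$ be a local coordinate at a point with trivial stabiliser. Taylor expansion maps $\mathfrak A$ onto $\g\otimes\C[t]/(t^r)$ by \cite[Section 5]{DKL}. Hence fusion products pull back to bricks of $\mathfrak A$, and non-isomorphic ones remain non-isomorphic. The pullback is the limit, as $\varepsilon\to0$, of the evaluation representations of $\mathfrak A$ at the points $t=\varepsilon z_i$. To see this, take a basis of $V$ adapted to $F$ and multiply its vectors of degree $d$ by $\varepsilon^d$.
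\end{rem}

\subsection{Constructible and Visible Functions}
\begin{defn}
A function $\Conf_k\to\Z$ is \emph{rationally constructible} if it is a finite integer combination of functions $\one_Y$, where each $Y$ is the common zero set of some polynomials in $\Q[\xi_3,\ldots,\xi_k]$. A function $\Conf_r\to\Z$ is \emph{visible for $\bl$} if it is a finite integer combination of the functions $z\mapsto m_{\beta,d}(\bl,z)$.
\end{defn}

Integer constants are visible, because $m_{0,0}=1$.

\begin{lem}\label{lem:easy}
Visible functions are rationally constructible.
\end{lem}
\begin{proof}
The substitutions $t\mapsto at+b$ with $a\ne0$ preserve $U(\g[t])_{\le d}$, so we may take $z=(0,1,\xi_3,\ldots,\xi_r)$. The modules $V(\lambda_i)$ are defined over $\Q$. Thus $\dim(F_dV)_\beta$ is the rank of a matrix with entries in $\Q[\xi_3,\ldots,\xi_r]$.
\end{proof}

All these ranks are maximal on a nonempty open set defined over $\Q$. We call the graded character on this set \emph{generic}.

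\subsection{Monomial Bases in Type $A$}
An \emph{exponent} is an element $p\in\Z_{\ge0}^{\Phi^+}$, which we also regard as a multiset of roots. We put $\wt p=\sum p_\alpha\alpha$ and $f^p=\prod f_\alpha^{p_\alpha}$, with the factors in a fixed order.

For $\g=\fsl_N$ we identify the root $\alpha_a+\cdots+\alpha_b$ with the interval of nodes $[a,b]$. Two roots $[a,b]$ and $[a',b']$ are \emph{strictly nested} if $a<a'\le b'<b$ or $a'<a\le b<b'$. Let $\Pi(\omega_j)$ consist of all sets of pairwise strictly nested roots containing the node $j$, including the empty set. For $\lambda=\omega_{j_1}+\cdots+\omega_{j_s}$, let $\Pi(\lambda)$ be the Minkowski sum $\Pi(\omega_{j_1})+\cdots+\Pi(\omega_{j_s})$. The following combines the basis theorem and the Minkowski property of Feigin, Fourier and Littelmann.

\begin{thm}[\cite{FFL}; see also {\cite[Section 1]{FFFM}}]\label{thm:FFL}
The vectors $f^pv_\lambda$ with $p\in\Pi(\lambda)$ form a basis of the $\fsl_N$-module $V(\lambda)$.
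\end{thm}

\section{Finite Point Sets inside Fusion Products}\label{sec:points}
In this section $\g$ is any simple Lie algebra. We fix dominant weights $\lambda_1,\ldots,\lambda_n$ and a nonzero sum of simple roots $\beta_0$, of height $h$. Only depths at most $\beta_0$ will be considered.

\subsection{Essential Exponents}
For $S\subseteq I$, put $\kappa_S(\alpha)=1$ if the support of $\alpha$ meets $S$, and $\kappa_S(\alpha)=0$ otherwise. Extend $\kappa_S$ additively to exponents, and define
\[
\kappa=\sum_{\emptyset\ne S\subseteq I}\mu_S\,\kappa_S,
\]
where the positive integers $\mu_S$ are distinct powers of $h+1$. We call a root \emph{thin} if all its coefficients in the simple roots are $0$ or $1$. An exponent is thin if it involves only thin roots.

\begin{lem}\label{lem:kappa}
\begin{enumerate}[label=(\alph*)]
\item If a root $\alpha$ is the weight of an exponent $q\ne\{\alpha\}$, then $\kappa(\alpha)<\kappa(q)$.
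\item If $p$ is thin, $\wt p=\wt q\le\beta_0$ and $\kappa(p)=\kappa(q)$, then $p=q$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $\kappa_S(\alpha)\le\kappa_S(q)$ for all $S$, with strict inequality for $S=I$.

(b) The numbers $\kappa_S(p)$ and $\kappa_S(q)$ are at most $h$. They are thus digits of the same number in base $h+1$, and they agree. Now $\kappa_I-\kappa_{I\setminus J}$ counts the roots with support contained in $J$. By inclusion and exclusion, $p$ and $q$ have the same multiset of supports. A thin root is the unique smallest root with its support, so $\wt p=\wt q$ forces $p=q$.
\end{proof}

Let $G_jV(\lambda)$ be the span of the vectors $f^pv_\lambda$ with $\kappa(p)\le j$. By Lemma~\ref{lem:kappa}(a), reordering a monomial changes it by monomials with smaller $\kappa$. Hence $f_\alpha G_j\subseteq G_{j+\kappa(\alpha)}$, and the $f_\alpha$ induce commuting operators on $\gr^GV(\lambda)$.

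We call $p$ \emph{$\lambda$-essential} if $f^pv_\lambda\notin G_{\kappa(p)-1}V(\lambda)$. A submultiset of an essential exponent is essential, and $G_jV(\lambda)$ is spanned by the $f^pv_\lambda$ with $p$ essential and $\kappa(p)\le j$. We give
\[
W=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)
\]
the tensor product filtration $G$, so that $\gr^GW=\bigotimes_i\gr^GV(\lambda_i)$.

\begin{lem}\label{lem:basis}
Let $p$ be a thin exponent with $\wt p\le\beta_0$.
\begin{enumerate}[label=(\alph*)]
\item The part of $\gr^GW$ of depth $\wt p$ and degree $\kappa(p)$ has a basis consisting of the vectors $\bigotimes_if^{p_i}v_{\lambda_i}$ with $\sum p_i=p$ and each $p_i$ $\lambda_i$-essential.
\item If $p=p'+p''$, where $p'$ is $\lambda'$-essential and $p''$ is $\lambda''$-essential, then $p$ is $(\lambda'+\lambda'')$-essential.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The vectors span by Lemma~\ref{lem:kappa}(b). They are nonzero, and by the same lemma they lie in different summands of the decomposition by the depths and degrees of the individual factors.

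(b) The embedding $V(\lambda'+\lambda'')\subseteq V(\lambda')\otimes V(\lambda'')$ maps $G_j$ into $G_j$. In the basis of (a), the coefficient of $f^{p'}v_{\lambda'}\otimes f^{p''}v_{\lambda''}$ in $f^p(v_{\lambda'}\otimes v_{\lambda''})$ is a positive integer.
\end{proof}

\subsection{Degeneration by Additional Factors}
Let $\rho=(\rho_l)_{l\in L}$ be a finite list of thin roots, with repetitions allowed. Let $Z_\rho$ be the set of maps $\phi\colon L\to\{1,\ldots,n\}$ such that the multiset $\{\rho_l:\phi(l)=i\}$ is $\lambda_i$-essential for every $i$. Distinct numbers $z_1,\ldots,z_n$ identify it with the point set
\[
Z_\rho(z)=\{(z_{\phi(l)})_{l\in L}:\phi\in Z_\rho\}\subset\C^L.
\]
The coordinates on $\C^L$ are denoted by $t_l$. The group $\Sigma_\rho$ of permutations of $L$ that preserve the list acts on $Z_\rho(z)$.

\begin{prop}\label{prop:points}
The weights $\lambda_1,\ldots,\lambda_n$ can be extended to a tuple $\bl=(\lambda_1,\ldots,\lambda_r)$ such that the following hold for every list $\rho$ of thin roots with sum at most $\beta_0$.
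\begin{enumerate}[label=(\alph*)]
\item For each $s$, the function $z\mapsto\dim\C[Z_\rho(z)]_{\le s}^{\Sigma_\rho}$ on $\Conf_r$ is visible for $\bl$.
\item If $\rho$ has no repetitions, the isomorphism class of $\Fus(\bl,z)$ determines which homogeneous polynomials agree on $Z_\rho(z)$ with a polynomial of smaller degree.
\end{enumerate}
\end{prop}
\begin{proof}
Put $M=(n-1)h+1$. Let $S_{n+1},\ldots,S_r$ be a list in which each nonempty $S\subseteq I$ occurs $M\mu_S$ times, and put $\lambda_j=h\sum_{i\in S_j}\omega_i$ for $j>n$. Fix $z\in\Conf_r$.

\emph{Step 1: induction from a subalgebra.} Let $\n_j$ be spanned by the $f_\alpha$ whose support misses $S_j$, and put $N_j=U(\n)/U(\n)\n_j$. The kernel of the surjection $N_j\to V(\lambda_j)$ is generated by the $f_{\alpha_i}^{h+1}$ with $i\in S_j$, so it vanishes in depths at most $\beta_0$. In these depths we may therefore replace $V$ by the $\n[t]$-module $\widetilde V=W\otimes\bigotimes_{j>n}N_j$.

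Evaluation at $z_{n+1},\ldots,z_r$ maps $\n[t]$ onto $\bigoplus_{j>n}\n$. The preimage of $\bigoplus_{j>n}\n_j$ is the subalgebra
\[
\fa=\bigoplus_{\alpha\in\Phi^+}f_\alpha\otimes q_\alpha\C[t],\qquad
q_\alpha=\prod_{j>n}(t-z_j)^{\kappa_{S_j}(\alpha)}.
\]
Here $q_\alpha$ is monic of degree $M\kappa(\alpha)$ and does not vanish at $z_1,\ldots,z_n$. The module $\bigotimes_{j>n}N_j$ is induced from the trivial $\fa$-module, so the tensor identity gives
\[
\widetilde V\cong U(\n[t])\otimes_{U(\fa)}W.
\]
The cyclic vector corresponds to $1\otimes w$, where $w=\bigotimes_{i\le n}v_{\lambda_i}$.

Let $F_dW$ be spanned by the vectors obtained from $w$ by products of elements $f_\alpha\otimes q_\alpha t^s$ of total degree at most $d$. Together with the $f_\alpha\otimes t^s$ for $s<M\kappa(\alpha)$, these elements form a basis of $\n[t]$ whose leading terms are the monomial basis. The PBW theorem gives
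\begin{equation}\label{eq:induced}
F_d\widetilde V=\bigoplus_uu\otimes F_{d-\deg u}W,
\end{equation}
where $u$ runs over the ordered monomials in the $f_\alpha\otimes t^s$ with $s<M\kappa(\alpha)$. In depths at most $\beta_0$ it follows that
\[
\sum_{\beta,d}\dim(F_dW/F_{d-1}W)_\beta\,x^\beta y^d
=\prod_{\alpha\in\Phi^+}\prod_{s=0}^{M\kappa(\alpha)-1}(1-x^\alpha y^s)\cdot\sum_{\beta,d}m_{\beta,d}(\bl,z)\,x^\beta y^d.
\]
Thus $\dim(F_dW)_\beta$ is visible for all $d$ and all $\beta\le\beta_0$.

\emph{Step 2: comparison of filtrations.} The element $f_\alpha\otimes q_\alpha t^s$ has degree at least $M\kappa(\alpha)$ and raises $G$ by at most $\kappa(\alpha)$. Hence $F_{Mj-1}W\subseteq G_{j-1}W$. Conversely, by Lagrange interpolation the operator $f_\alpha^{(i)}$ on $W$ is given by $f_\alpha\otimes q_\alpha P$ with $\deg P\le n-1$. A monomial of weight $\beta\le\beta_0$ has at most $h$ factors, so $(G_{j-1}W)_\beta\subseteq F_{M(j-1)+(n-1)h}W$. By the choice of $M$,
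\begin{equation}\label{eq:compare}
(F_{Mj-1}W)_\beta=(G_{j-1}W)_\beta\qquad(\beta\le\beta_0).
\end{equation}

\emph{Step 3: the point set.} Let $p$ be the multiset underlying $\rho$, and put $\beta=\wt p$ and $j=\kappa(p)$. Define a linear map $P\mapsto\widehat P$ from $\C[t_l:l\in L]$ to $U(\fa)$ by
\[
\prod_lt_l^{s_l}\longmapsto\prod_l\bigl(f_{\rho_l}\otimes q_{\rho_l}t^{s_l}\bigr).
\]
Let $0\le s<M$. A product contributing to $(F_{Mj+s}W)_\beta$ has an exponent $p'$ with $\kappa(p')\le j$. If $\kappa(p')<j$, it maps $w$ into $G_{j-1}W$. Otherwise $p'=p$ by Lemma~\ref{lem:kappa}(b). So, modulo $G_{j-1}W$, the space $(F_{Mj+s}W)_\beta$ consists of the vectors $\widehat Pw$ with $\deg P\le s$.

Each $\phi\in Z_\rho$ determines a basis vector $w_\phi$ of Lemma~\ref{lem:basis}(a). Two maps give the same vector exactly when they lie in the same $\Sigma_\rho$-orbit. Expanding the action on the tensor product, we find
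\[
\widehat Pw\equiv\sum_{\phi\in Z_\rho}\Bigl(\prod_lq_{\rho_l}(z_{\phi(l)})\Bigr)P\bigl((z_{\phi(l)})_l\bigr)\,w_\phi\pmod{G_{j-1}W}.
\]
The product in brackets is nonzero and constant on orbits. Up to a rescaling of the basis, the right-hand side is therefore the $\Sigma_\rho$-symmetrisation of $P$, restricted to $Z_\rho(z)$. With \eqref{eq:compare} we obtain isomorphisms
\begin{equation}\label{eq:iso}
(F_{Mj+s}W/F_{Mj-1}W)_\beta\cong\C[Z_\rho(z)]_{\le s}^{\Sigma_\rho}\qquad(0\le s<M),
\end{equation}
compatible with the inclusions as $s$ grows. Every function on $Z_\rho(z)$ is given by a polynomial of degree at most $(n-1)|L|<M$, so larger $s$ add nothing. This proves (a).

For (b), let $P$ be homogeneous of degree $s<M$. The leading term of $\widehat P$ in $U(\n[t])$ is obtained by replacing each $q_\alpha$ by $t^{M\kappa(\alpha)}$, so it does not depend on $z$. By \eqref{eq:induced}, it kills the generator of $\Fus(\bl,z)$ if and only if $\widehat Pw\in F_{Mj+s-1}W$. By \eqref{eq:iso}, this means that $P$ restricts to an element of $\C[Z_\rho(z)]_{\le s-1}$.
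\end{proof}

\section{Covering Problems in Type $A$}\label{sec:graphs}
We now take $\g=\fsl_N$, so that all roots are thin. The next lemma is a form of the monomial degeneration of \cite{FFR,FFFM}. We include a proof for our function $\kappa$.

\begin{lem}\label{lem:typeA}
An exponent of weight at most $\beta_0$ is $\lambda$-essential if and only if it lies in $\Pi(\lambda)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:basis}(a) and Theorem~\ref{thm:FFL}, both sets have $\dim V(\lambda)_\beta$ elements of each weight $\beta\le\beta_0$. Either inclusion therefore suffices.

First let $\lambda=\omega_j$, so that $V(\lambda)=\bigwedge^j\C^N$. A root vector kills $v_\lambda$ unless its root contains $j$. If two roots containing $j$ have the same first node or the same last node, the product of their root vectors kills $v_\lambda$. If $a<a'\le j\le b<b'$, then
\[
f_{[a,b]}f_{[a',b']}v_\lambda=\pm f_{[a,b']}f_{[a',b]}v_\lambda.
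\]
No $\kappa_S$ is larger on the right than on the left, and $\kappa_{\{a,b'\}}$ is smaller. Hence every essential exponent lies in $\Pi(\omega_j)$, and the lemma holds for $\omega_j$. For general $\lambda$, every element of $\Pi(\lambda)$ of weight at most $\beta_0$ is then essential by Lemma~\ref{lem:basis}(b).
\end{proof}

Let $\Omega\subset\Z$ be finite, and consider graphs whose vertex sets are subsets of $\Omega$. We identify an edge joining $x<y$ with the closed real interval $[x,y]$.

\begin{defn}
A graph is \emph{laminar} if any two of its edges are disjoint or one contains the other. Given graphs $\Gamma_1,\ldots,\Gamma_n$ and $\nu\in\Z_{\ge0}^\Omega$, a \emph{cover} of $\nu$ is a tuple $(X_1,\ldots,X_n)$, where $X_i$ is an independent set of vertices of $\Gamma_i$ and $\sum_i\one_{X_i}=\nu$. We write $D_\nu(z)\subseteq\C^\Omega$ for the span of the differences between the vectors $\sum_iz_i\one_{X_i}$, as the cover varies.
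\end{defn}

\begin{exam}
Let $\Gamma_1,\Gamma_2,\Gamma_3$ be the single edges $[1,2]$, $[2,3]$, $[1,3]$, each with two vertices. The covers of $\nu=(1,1,1)$ are $(\{1\},\{2\},\{3\})$ and $(\{2\},\{3\},\{1\})$. So $D_\nu(z)$ is the line through $(z_1-z_3,z_2-z_1,z_3-z_2)$, which determines $\xi_3$.
\end{exam}

Fix laminar graphs $\Gamma_1,\ldots,\Gamma_n$, and let $E$ be the union of their edge sets. Edges of different graphs may cross. Choose distinct numbers $\varepsilon_e\in(0,\frac14)$ for $e\in E$, with longer edges receiving larger numbers. The \emph{base intervals} are
\[
B_x=[x-\tfrac14,x+\tfrac14]\quad(x\in\Omega),\qquad
B_e=[x-\varepsilon_e,y+\varepsilon_e]\quad(e=[x,y]\in E).
\]
A \emph{slot system} is a finite multiset of points of $\frac12\Z$, called slots. A multiset of base intervals \emph{fits} a slot system if each of its members can be assigned to a slot that it contains, in such a way that the intervals assigned to any one slot are distinct and totally ordered by inclusion.

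\begin{lem}\label{lem:slots}
There are positive integers $c_e$ for $e\in E$ and slot systems $\Lambda_1,\ldots,\Lambda_n$ with the following property. The multiset with $c_e$ copies of each $B_e$ and $p_x$ copies of each $B_x$ fits $\Lambda_i$ if and only if $(p_x)_{x\in\Omega}=\one_X$ for an independent set $X$ of $\Gamma_i$.
\end{lem}
\begin{proof}
Define recursively $c_e=|\Omega|+\sum_{e'\subsetneq e}(c_{e'}+1)$, where $e'$ runs over $E$. Fix $i$, and call the edges of $\Gamma_i$ active.

Each $e\in E$ contains a point $s_e\in\frac12+\Z$ such that every active edge containing $s_e$ contains $e$. Indeed, among the active edges that do not contain $e$, the maximal ones are pairwise disjoint closed intervals. They cannot cover the connected set $e$. As their endpoints are integers, they miss a point of $e\cap(\frac12+\Z)$.

Put one slot at each vertex of $\Gamma_i$. For each $e\in E$ put $b_e$ further slots at $s_e$, said to belong to $e$. If $e$ is inactive, take $b_e=c_e$. If $e$ is active, choose $b_e$ so that $e$ contains exactly $c_e+1$ slots. This is possible by induction on inclusion, with $1\le b_e\le c_e+1$: the other slots in $e$ lie at vertices or belong to edges $e'\subsetneq e$, so there are at most $c_e$ of them. This defines $\Lambda_i$.

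Suppose that the multiset fits. The interval $B_x$ contains one slot if $x$ is a vertex of $\Gamma_i$, and none otherwise. So $(p_x)=\one_X$ for a set $X$ of vertices. If both ends of an active edge $e=[x,y]$ lay in $X$, then $B_e$ could use neither the slot at $x$ nor the slot at $y$, since it is incomparable with $B_x$ and $B_y$. This leaves $c_e-1$ slots for $c_e$ copies. Hence $X$ is independent.

Conversely, let $X$ be independent. Assign $B_x$ to the slot at $x$ for $x\in X$. For inactive $e$, assign the copies of $B_e$ to the slots belonging to $e$. For active $e$, assign them to all but one of the slots in $e$, omitting the slot at an endpoint in $X$ if there is one. The active edges through a given point form a chain, and so do their base intervals. If one of these shares a slot with $B_x$, then $x$ is interior to its edge, so it contains $B_x$. If it shares a slot with an inactive $B_e$, it contains $B_e$ by the choice of $s_e$. No slot receives more than one interval besides the active ones. So the multiset fits.
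\end{proof}

It matters that the numbers $c_e$ do not depend on $i$. This will let a sign character distribute the intervals $B_e$ evenly among the tensor factors.

\begin{prop}\label{prop:graphs}
Let $\Gamma_1,\ldots,\Gamma_n$ be laminar graphs. There are $N$, $r\ge n$ and dominant weights $\bl=(\lambda_1,\ldots,\lambda_r)$ of $\fsl_N$ such that, for every $\nu$ admitting a cover,
\begin{enumerate}[label=(\alph*)]
\item the function $z\mapsto\dim D_\nu(z)$ is visible for $\bl$;
\item the isomorphism class of $\Fus(\bl,z)$ determines the subspace $D_\nu(z)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: roots and weights.} Take $c_e$ and $\Lambda_i$ from Lemma~\ref{lem:slots}. Choose $n$ distinct small translates of each $B_x$ and $nc_e$ distinct small translates of each $B_e$. The endpoints of the base intervals are distinct and lie outside $\frac12\Z$. So we may assume that all endpoints of translates are distinct, that a translate contains the same slots as its base interval, and that translates of different base intervals are nested exactly when the base intervals are. Distinct translates of the same interval are never nested.

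Choose a finite set of real numbers that avoids these endpoints, contains all positions of slots, and has a point between any two consecutive endpoints. Regard its elements, in increasing order, as the nodes of the Dynkin diagram of $\fsl_N$. Each translate gives a root, consisting of the nodes it contains. Distinct translates give distinct roots, which are strictly nested exactly when the translates are nested. For $i\le n$, let $\lambda_i$ be the sum of the fundamental weights at the slots of $\Lambda_i$.

Suppose that $\nu$ has a cover, so that $\nu_x\le n$. Let $L$ be a disjoint union of sets $L_x$ of size $\nu_x$ and sets $L_e$ of size $nc_e$. We say that their elements have base interval $B_x$ and $B_e$ respectively. Consider the lists $\rho$ that assign to each $l\in L$ the root of some translate of its base interval. There are finitely many $\nu$ and $\rho$. Choose $\beta_0$ above the sums of all these lists, and take $\bl$ from Proposition~\ref{prop:points}.

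\emph{Step 2: isotypic components.} Fix $\nu$. By Lemma~\ref{lem:typeA}, a map $\phi$ lies in $Z_\rho$ if and only if, for each $i$, the base intervals of the elements of $\phi^{-1}(i)$ fit $\Lambda_i$. Thus $Z=Z_\rho$ does not depend on $\rho$, and it is stable under $\prod_x\Sym(L_x)\times\prod_e\Sym(L_e)$. There are enough translates for every Young subgroup of this product, including the trivial one, to occur as $\Sigma_\rho$.

Divide each $L_e$ into $c_e$ blocks of size $n$. Put
\[
H=\prod_x\Sym(L_x)\times\prod_{\text{blocks }K}\Sym(K),
\]
and let $\chi$ be the character of $H$ that is trivial on each $\Sym(L_x)$ and is the sign on each $\Sym(K)$. Every character of a symmetric group is an integer combination of characters induced from the trivial characters of Young subgroups. By Frobenius reciprocity and Proposition~\ref{prop:points}(a), the dimension of the $\chi$-isotypic component of $\C[Z(z)]_{\le s}$ is therefore visible for each $s$.

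\emph{Step 3: the two lowest degrees.} Let $\Delta$ be the product of the Vandermonde determinants of the blocks, and $s_0$ its degree. The polynomials that transform by $\chi$ are the products of $\Delta$ with $H$-invariant polynomials. The subset $Z^\circ$ of $Z(z)$ where $\Delta\ne0$ corresponds to the maps $\phi\in Z$ that are bijective on every block. Such a map sends exactly $c_e$ elements of $L_e$ to each $i$.

Put $\pi_x=\sum_{l\in L_x}t_l$. By Lemma~\ref{lem:slots}, the image of $Z^\circ$ under $(\pi_x)_{x\in\Omega}$ is exactly the set of vectors $\sum_iz_i\one_{X_i}$ given by the covers of $\nu$. The $H$-invariant linear forms are spanned by the $\pi_x$ and the sums over blocks, and the latter are constant on $Z^\circ$. So the $\chi$-component of $\C[Z(z)]_{\le s_0+1}$ is spanned by $\Delta$ and the $\Delta\pi_x$, and has dimension $1+\dim D_\nu(z)$. This proves (a).

The homogeneous polynomial $\Delta\sum_xa_x\pi_x$ restricts to an element of $\C[Z(z)]_{\le s_0}$ if and only if it restricts to a scalar multiple of $\Delta$, as one sees by projecting to the $\chi$-component. This happens exactly when the functional $(a_x)$ vanishes on $D_\nu(z)$. Hence (b) follows from Proposition~\ref{prop:points}(b).
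\end{proof}

\section{The Universality of Fusion Products}\label{sec:main}
It remains to show that the spaces $D_\nu(z)$ are sufficiently general. We use additional graphs to impose linear relations between the vertices.

\begin{lem}\label{lem:matrix}
Let $A(z)=\sum_{i=1}^kz_iA_i$, where the $A_i$ are integer $a\times b$ matrices such that
\begin{enumerate}[label=(\roman*)]
\item every column of every $A_i$ has sum zero;
\item for $s_1,\ldots,s_k\in\{0,1\}^b$, we have $\sum_iA_is_i=0$ if and only if $s_1=\cdots=s_k$.
\end{enumerate}
Then there are laminar graphs $\Gamma_1,\ldots,\Gamma_n$ with $n\ge k$, a vector $\nu$ admitting a cover, and a linear surjection $\tau\colon\C^\Omega\to\C^a$ such that
\[
D_\nu(z)=\tau^{-1}\bigl(\im A(z_1,\ldots,z_k)\bigr)\qquad\text{for all }z\in\Conf_n.
\]
\end{lem}
\begin{proof}
Write the $j$-th column of $A_i$ as $u_{ij}^+-u_{ij}^-$, where the vectors $u_{ij}^\pm$ have positive integer entries, all at most $\ell$ say. Let $\Omega$ consist of vertices $x_{ij}^\pm$ and vertices $y_{cl}$ for $1\le c\le a$ and $1\le l\le\ell$. Place them in $\Z$ so that $x_{ij}^-$ and $x_{ij}^+$ are consecutive, every $x$ precedes every $y$, and $y_{c1}$ precedes $y_{cl}$ for $l>1$. We identify vertices with basis vectors of $\Z^\Omega$.

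Let $\tau$ send $x_{ij}^\pm$ to $u_{ij}^\pm$ and $y_{cl}$ to the $c$-th unit vector. The \emph{mass} of a vertex is the sum of the entries of its image. Masses are positive, and $x_{ij}^+$ and $x_{ij}^-$ have equal mass by (i).

For $i\le k$, let $\Gamma_i$ consist of the $b$ disjoint edges $[x_{ij}^-,x_{ij}^+]$. Consider also the following stars:
\begin{itemize}
\item for each $x_{ij}^\pm$, the star with this centre and leaves $y_{cl}$, where $1\le c\le a$ and $l\le(u_{ij}^\pm)_c$;
\item for each $c$ and each $l>1$, the star with centre $y_{c1}$ and the single leaf $y_{cl}$.
\end{itemize}
Each centre precedes its leaves, so these graphs are laminar. For a star $\sigma$, let $d_\sigma$ be the sum of its leaves minus its centre. Then $\tau(d_\sigma)=0$. Modulo the $d_\sigma$, every vertex is an integer combination of the $y_{c1}$. Hence the $d_\sigma$ generate $\Z^\Omega\cap\Ker\tau$.

For $s\in\{0,1\}^b$, the vector $\sum_{i,j}s(j)(x_{ij}^+-x_{ij}^-)$ lies in $\Ker\tau$ by (ii). Write each of these vectors as an integer combination of the $d_\sigma$, and let $R\ge1$ bound the absolute values of all the coefficients. Let $\Gamma_{k+1},\ldots,\Gamma_n$ consist of $2R$ copies of each star. Define a \emph{base cover} by choosing all the $x_{ij}^-$ in $\Gamma_i$ for $i\le k$, the centre in $R$ copies of each star, and all the leaves in the other $R$ copies. Let $\nu$ be the vector it covers.

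Each set in the base cover is an independent set of maximal mass, and all covers of $\nu$ have the same total mass. So every cover chooses exactly one end of each edge of $\Gamma_1,\ldots,\Gamma_k$, and either the centre or all the leaves of each star. Let $s_i\in\{0,1\}^b$ record which $x_{ij}^+$ are chosen in $\Gamma_i$. Applying $\tau$ to $\sum_i\one_{X_i}=\nu$ gives $\sum_iA_is_i=0$, so the $s_i$ are all equal to some $s$. Every $s\in\{0,1\}^b$ occurs, because the change in $\Gamma_1,\ldots,\Gamma_k$ can be cancelled by switching at most $R$ copies of each star.

For such a cover, $\tau(\sum_iz_i\one_{X_i})$ differs from its value on the base cover by $A(z)s$. Therefore $\tau(D_\nu(z))=\im A(z)$. Finally, take two copies $\Gamma_i,\Gamma_{i'}$ of a star $\sigma$ with different choices in the base cover. Exchanging these choices shows that $(z_i-z_{i'})d_\sigma\in D_\nu(z)$. Thus $\Ker\tau\subseteq D_\nu(z)$.
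\end{proof}

\begin{thm}[Universality theorem]\label{thm:main}
Let $k\ge3$ and $\varphi\colon\Conf_k\to\Z$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The function $\varphi$ is rationally constructible.
\item There are $N$, $r\ge k$, dominant weights $\bl=(\lambda_1,\ldots,\lambda_r)$ of $\fsl_N$ and integers $n_{\beta,d}$, almost all zero, such that
\[
\varphi(z_1,\ldots,z_k)=\sum_{\beta,d}n_{\beta,d}\,m_{\beta,d}(\bl,z)\qquad\text{for all }z\in\Conf_r.
\]
\item Such an identity holds for some simple Lie algebra.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (b) implies (c). Assume (c). By Lemma~\ref{lem:easy}, $\varphi$ takes finitely many values, and in the coordinates $\xi_j$ its fibres are projections of sets constructible over $\Q$. Chevalley's theorem gives (a).

Assume (a), and suppose first that $\varphi=\one_Y$, where $Y$ is the zero set of polynomials $g_i=\sum_\mu g_{i,\mu}\,\mu$ over $\Q$. Here $\mu$ runs over the monomials in $\xi_3,\ldots,\xi_k$ of degree at most some $\delta\ge1$. Consider the linear system
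\begin{align*}
(z_2-z_1)\,u_{\xi_j\mu}&=(z_j-z_1)\,u_\mu&&(3\le j\le k,\ \deg\mu<\delta),\\
(z_2-z_1)\textstyle\sum_\mu g_{i,\mu}u_\mu&=0&&(\text{all }i)
\end{align*}
in unknowns $u_\mu$. The first line says that $u_\mu=\mu(\xi)u_1$, so the solution space has dimension $\one_Y(z)$. The matrix of the system has rank $\text{const}-\one_Y(z)$ on $\Conf_k$. Its entries are rational linear forms in $z$ that vanish at $(1,\ldots,1)$.

Take the direct sum of this matrix with the diagonal matrix with entries $z_1-z_2,\ldots,z_{k-1}-z_k$. Append a row that makes all column sums zero, and clear denominators. The resulting matrix $A'(z)=\sum z_iA_i'$, with $b$ columns say, still has rank $\text{const}-\one_Y(z)$ on $\Conf_k$. Moreover, for $\epsilon\in\{0,1\}^k$ we have $A'(\epsilon)=0$ exactly when $\epsilon$ is constant. For a $b\times b$ matrix $C$ with columns $C_j$, and $s_1,\ldots,s_k\in\{0,1\}^b$,
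\[
\sum_iA_i'Cs_i=\sum_jA'\bigl(s_1(j),\ldots,s_k(j)\bigr)\,C_j.
\]
This is zero if all $s_i$ agree, and otherwise it is a nonzero linear function of $C$. Choose a nonsingular integer matrix $C$ outside the kernels of these finitely many functions. Then $A(z)=A'(z)C$ satisfies the hypotheses of Lemma~\ref{lem:matrix}. That lemma gives laminar graphs and a vector $\nu$ with
\[
\dim D_\nu(z)=\dim\Ker\tau+\rank A(z)=\text{const}-\one_Y(z_1,\ldots,z_k).
\]

In general, $\varphi$ is an integer combination of finitely many functions $\one_Y$. Make the construction for each $Y$, with the vertex sets in disjoint intervals of $\Z$. Add empty graphs so that all the families have the same length $n$, and let $\Gamma_i$ be the disjoint union of their $i$-th members. These graphs are laminar. Each vector $\nu$, extended by zero, has the same covers as before. By Proposition~\ref{prop:graphs}(a), all the functions $\one_Y$ are visible for a single $\bl$. This proves (b).
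\end{proof}

\begin{exam}
Let $\theta\ne0,1$ be an algebraic number. For a suitable fusion product of simple modules, the graded character decides whether $(z_3-z_1)/(z_2-z_1)$ is a Galois conjugate of $\theta$.
\end{exam}

We say that a point of $\Conf_r$ \emph{extends} its first $k$ coordinates.

\begin{cor}\label{cor:generic}
Let $k\ge3$ and $z,z'\in\Conf_k$. Let $\g$ range over all simple Lie algebras and $\bl$ over all tuples of at least $k$ dominant weights.
\begin{enumerate}[label=(\alph*)]
\item The ratios $\xi_3,\ldots,\xi_k$ of $z$ are algebraically independent over $\Q$ if and only if, for all $\g$ and $\bl$, some extension of $z$ has the generic graded character.
\item The configurations $z$ and $z'$ are related by an affine map and a field automorphism of $\C$ if and only if, for all $\g$ and $\bl$, they have extensions with equal graded characters.
\end{enumerate}
\end{cor}
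\begin{proof}
(a) If the ratios are independent, choose an extension with independent ratios. It lies in the generic open set, which is affine invariant and defined over $\Q$. If they satisfy a nontrivial equation, apply Theorem~\ref{thm:main} to its zero set. We obtain a visible function that is generically $0$ and equals $1$ on every extension of $z$.

(b) By Lemma~\ref{lem:easy}, graded characters are invariant under affine maps and field automorphisms. If $z$ and $z'$ are not so related, some polynomial over $\Q$ vanishes on the ratios of exactly one of them. Apply Theorem~\ref{thm:main} to its zero set.
\end{proof}

Each $\dim(F_dV)_\beta$ is at most its generic value. So where the graded character is not generic, the sequence of dimensions $\dim F_dV$ is not generic either.

The graded character cannot separate conjugate configurations, but the module structure can.

\begin{thm}[Reconstruction theorem]\label{thm:torelli}
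For every $k\ge3$ there are $N$, $r\ge k$ and dominant weights $\bl=(\lambda_1,\ldots,\lambda_r)$ of $\fsl_N$ with the following property. If $\Fus(\bl,z)\cong\Fus(\bl,z')$ as $\fsl_N[t]$-modules, then an affine map of $\C$ carries $(z_1,\ldots,z_k)$ to $(z_1',\ldots,z_k')$.
\end{thm}
\begin{proof}
The column $A(z)=(z_1-z_2,\ldots,z_{k-1}-z_k,z_k-z_1)^{T}$ satisfies the hypotheses of Lemma~\ref{lem:matrix}. By Proposition~\ref{prop:graphs}(b), the isomorphism class determines the line that it spans.
\end{proof}

By Remark~\ref{rem:alia}, every automorphic Lie algebra based on this $\fsl_N$ has a $(k-2)$-parameter family of pairwise non-isomorphic bricks supported at one orbit, all of them limits of irreducible representations with the same highest weights $\bl$.

\section{A Jump in Every Rank at Least Three}\label{sec:rank}
The rank in Theorem~\ref{thm:main} is large. In this section we apply Proposition~\ref{prop:points} directly to show that graded characters already jump in rank three.

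Let $\g$ have rank at least three. Choose a path of three nodes in its Dynkin diagram and label them $1,2,3$ in order, so that any multiple bond joins $2$ and $3$. We use the list $\rho$ of the four thin roots
\[
a=\alpha_1+\alpha_2,\qquad b=\alpha_2,\qquad c=\alpha_2+\alpha_3,\qquad e=\alpha_1+\alpha_2+\alpha_3,
\]
and take $\beta_0$ to be their sum. Comparing the individual $\kappa_S$ gives
\begin{equation}\label{eq:ineq}
\kappa(\alpha_1)<\kappa(a),\qquad\kappa(\alpha_3)<\kappa(c),\qquad\kappa(b)+\kappa(e)<\kappa(a)+\kappa(c).
\end{equation}

\begin{lem}\label{lem:rank3}
The nonempty $\omega_1$-essential subsets of $\{a,b,c,e\}$ are $\{a\}$ and $\{e\}$, and the nonempty $\omega_3$-essential subsets are $\{c\}$ and $\{e\}$. The sets $\{a,c\}$, $\{a,b,e\}$ and $\{b,c,e\}$ are $2\omega_2$-essential, while $\{a,b,c\}$ is not.
\end{lem}
\begin{proof}
In each case we write $v$ for the highest weight vector. By Lemma~\ref{lem:kappa}(a), a single root $\alpha$ is essential if and only if $f_\alpha v\ne0$.

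For $\omega_1$ we have $f_bv=f_cv=f_{\alpha_1}^2v=0$, so only $\{a,e\}$ remains to be excluded. Commute $f_b$ and $f_c$ to the right in $f_cf_bf_{\alpha_1}^2v=0$. Up to the order of factors, we get a nonzero multiple of $f_af_ev$ and, if $b+e$ is a root, a multiple of $f_{\alpha_1}f_{b+e}v$. In that case $\kappa(b+e)=\kappa(e)$, so the second term is lower by \eqref{eq:ineq}. Hence $\{a,e\}$ is not essential. The argument for $\omega_3$ is the same with $1$ and $3$ exchanged.

For $2\omega_2$, commute $f_{\alpha_1}$ and $f_{\alpha_3}$ to the right in $f_{\alpha_1}f_{\alpha_3}f_b^3v=0$. Up to the order of factors, we get a nonzero multiple of $f_af_bf_cv$ and a multiple of $f_b^2f_ev$. By \eqref{eq:ineq}, $\{a,b,c\}$ is not essential.

The remaining claims follow from Lemma~\ref{lem:basis}(b) once we know that $\{b,e\}$ is $\omega_2$-essential. Every root of an $\omega_2$-essential exponent involves $\alpha_2$. So the candidates of weight $b+e$ are $\{b,e\}$, $\{a,c\}$ and the single root $b+e$, which exists only if the subdiagram has type $C_3$. Since $\{a,c\}$ has larger $\kappa$ than $\{b,e\}$, it suffices to show that $f_bf_ev$ is nonzero and, in type $C_3$, not a multiple of $f_{b+e}v$. It is nonzero because $f_ev$ is an eigenvector of $h_2$ with positive eigenvalue. In type $C_3$, take $v=u_1\wedge u_2\in\bigwedge^2\C^6$, where $u_{\pm1},u_{\pm2},u_{\pm3}$ is the standard weight basis. Then $u_3\wedge u_{-3}$ occurs in $f_bf_ev$ but not in $f_{b+e}v$.
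\end{proof}

\begin{thm}\label{thm:rank3}
Let $\g$ be a simple Lie algebra of rank at least three. There are dominant weights $\bl=(\omega_1,\omega_1,2\omega_2,2\omega_2,\omega_3,\omega_3,\lambda_7,\ldots,\lambda_r)$ for which $\one_Y$ is visible, where $Y\subset\Conf_r$ is the hypersurface on which the polynomials
\[
P_1=(t-z_1)(t-z_2),\qquad P_2=(t-z_3)(t-z_4),\qquad P_3=(t-z_5)(t-z_6)
\]
are linearly dependent. In particular, the graded character is not generic at any extension of $(1,-1,2,-2,3,-3)$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:points} with $n=6$, and let $T_i$ be the set of zeros of $P_i$. By Lemma~\ref{lem:rank3}, the set $Z=Z_\rho(z)$ lies in the grid
\[
X=\{t_a\in T_1\cup T_2,\quad t_b\in T_2,\quad t_c\in T_2\cup T_3,\quad t_e\in T_1\cup T_2\cup T_3\}.
\]
Its complement $Z'=X\setminus Z$ is the union of the subsets
\[
X_1=\{t_a=t_e\in T_1\},\qquad X_2=\{t_a=t_b=t_c\},\qquad X_3=\{t_c=t_e\in T_3\},
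\]
together with $X_4=\{t_a=t_c=t_e\}$ if $\{a,c,e\}$ is not $2\omega_2$-essential.

We pass from $Z$ to $Z'$ by the Cayley--Bacharach argument. Let $g_l$ be the monic polynomial whose zeros are the values of $t_l$ on $X$. The form
\[
\langle P,Q\rangle=\sum_X\frac{PQ}{\prod_lg_l'(t_l)}
\]
on functions on $X$ is nondegenerate. It vanishes when $\deg P+\deg Q<12$, since $\sum_l(\deg g_l-1)=12$. Counting the monomials of degree less than $\deg g_l$ in each $t_l$, we see that $\C[X]_{\le8}$ is the orthogonal complement of $\C[X]_{\le3}$. So its elements vanishing on $Z$ form a space of dimension $|Z'|-\dim\C[Z']_{\le3}$. Therefore
\begin{equation}\label{eq:CB}
\dim\C[Z]_{\le8}=\text{const}-\dim J,
\end{equation}
where $J$ is the space of elements of $\C[X]_{\le3}$ vanishing on $Z'$.

Put $x=t_e$, $y=t_b$, $u=t_a-t_e$ and $w=t_c-t_e$. An element of $\C[X]_{\le3}$ is given by a unique polynomial
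\[
Q=Q_0(x,y)+uQ_1(u,x,y)+wQ_2(w,x,y)+uwQ_3(u,w,x,y)
\]
of degree at most $3$ and of degree at most $1$ in $y$. On $X_1$ we have $u=0$, and for each $x\in T_1$ the variables $w$ and $y$ take four and two values independently. So $Q$ vanishes on $X_1$ if and only if $P_1(x)$ divides $Q_0$ and $Q_2$. Likewise $Q$ vanishes on $X_3$ if and only if $P_3(x)$ divides $Q_0$ and $Q_1$. Together these conditions say that
\[
Q=\gamma_1wP_1(x)+\gamma_3uP_3(x)+uwQ_3,\qquad\gamma_1,\gamma_3\in\C,\quad\deg Q_3\le1.
\]
Such a polynomial always vanishes on $X_4$. On $X_2$ we have $u=w=y-x$, and $x$ takes six values. So $Q$ vanishes there if and only if
\[
\gamma_1P_1(x)+\gamma_3P_3(x)=(x-y)\,Q_3(y-x,y-x,x,y)\qquad(x\in\C,\ y\in T_2).
\]
Setting $x=y$ shows that $\gamma_1P_1+\gamma_3P_3=\gamma_2P_2$ for some $\gamma_2$. Given such a relation, the condition becomes
\[
Q_3(y-x,y-x,x,y)=\gamma_2(x+y-z_3-z_4),
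\]
which determines $Q_3$ up to the span of $t_a-t_b$ and $t_c-t_b$. The space of linear relations between $P_1,P_2,P_3$ has dimension $\one_Y(z)$, since $P_1$ and $P_3$ are independent. Hence $\dim J=2+\one_Y(z)$, and the theorem follows from \eqref{eq:CB} and Proposition~\ref{prop:points}(a).
\end{proof}

\section{Further Directions}\label{sec:further}
By Corollary~\ref{cor:generic}, a formula for graded characters that is valid for all weights and all points would have to detect every algebraic relation between the ratios. It is therefore natural to restrict the rank, the number of factors or the points.

\subsection{Fixed Rank}
Fusion products of simple $\fsl_2$-modules are independent of the points \cite{FL}, and Theorem~\ref{thm:rank3} covers every rank from three onwards. We have not settled the types $A_2$, $B_2$ and $G_2$. Nor do we know whether a single Lie algebra suffices in Theorem~\ref{thm:main}.

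\subsection{Few Factors and Generic Points}
Our construction uses many factors whose positions play no role in the result. It would be interesting to know which algebraic numbers occur as jumps for fusion products with exactly three factors. It also remains to compute the generic graded character, which is the generalised Kostka polynomial of \cite{FL}. Proposition~\ref{prop:graphs} and Lemma~\ref{lem:matrix} show that it already records the generic ranks of matrices of linear forms.

\end{document}
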